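\documentclass[leqno,12pt]{amsart}

\usepackage{amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\J}{\mathcal J}
\newcommand{\Jmin}{\mathcal J_{\min}}
\newcommand{\Pol}{\mathcal P}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Invariant K\"ahler structures and spherical roots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A compact multiplicity free Hamiltonian manifold may carry several non-isomorphic invariant compatible complex structures.
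We prove that the space of all these structures is contractible as soon as it is not empty, and that they all degenerate to one and the same smooth spherical variety.
In particular, a smooth projective spherical variety is determined up to equivariant deformation by its weight lattice and a moment polytope.
This extends the uniqueness part of Delzant's theorem on toric K\"ahler manifolds to all compact connected groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\omega)$ be a compact symplectic manifold.
A basic problem is to describe the space of complex structures for which $\omega$ is a K\"ahler form, and first of all to decide whether it is connected.
This space is weakly contractible for rational ruled surfaces~\cite{AGK}, but symplectomorphic algebraic surfaces need not be deformation equivalent~\cite{Ca}.

The same problem arises for structures invariant under a Hamiltonian action of a compact connected group $K$.
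For toric manifolds the answer is classical: an invariant compatible complex structure exists, it is unique up to isomorphism, and the metrics are given by convex potentials; see~\cite{De,Ab}.

The non-abelian counterparts of toric manifolds are the \textsl{multiplicity free manifolds}, which were classified by Knop~\cite{Kn4}.
Woodward found that they may have no invariant compatible complex structure~\cite{Wo1}, or several non-isomorphic ones~\cite[Remark~4.4]{Wo2}; further examples are given in~\cite{GVW}.
Each such structure is a spherical variety~\cite{HW}.
Losev proved that its spherical roots determine it~\cite{Lo1}, and Cupit-Foutou, Pezzini and Van Steirteghem described the sets of spherical roots which occur~\cite{CPV}.
These results list the isomorphism classes.
To our knowledge, it has remained open how the classes fit together, and even whether they are deformation equivalent.

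We solve this problem for all compact multiplicity free manifolds, with no rationality assumption on $\omega$: the space of invariant compatible complex structures is empty or contractible (Theorem~\ref{main}).
Moreover, there is a canonical isomorphism class to which all the others degenerate (Theorem~\ref{contraction}).

The proof uses one Hamiltonian circle action, chosen independently of the complex structure.
We show that the orbit of every invariant compatible complex structure under this circle bounds a holomorphic disc of such structures.
The disc is given by a Poisson integral, so it depends continuously on the structure, and we move to its center.
This is a symplectic analogue of the torus action by which Alexeev and Brion contract their moduli schemes~\cite{AB}.
The idea of continuing a Hamiltonian flow to complex time is also well known; see~\cite{Do,MN}.

\bigbreak
\noindent\textbf{Main notation.}
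We write $G$ for the complexification of $K$ and $\g$ for its Lie algebra.
After passing to a finite cover, $G$ is the product of a torus and a simply connected semisimple group.
We fix a Borel subgroup $B$ and a maximal torus $T\subset B$ such that $T\cap K$ is a maximal torus of $K$.
The set of simple roots is $S$.
Real weights are regarded as linear forms on $\g$ vanishing on the root spaces.
Spaces of tensors and of diffeomorphisms carry the $C^\infty$ topology.

\section{Spherical varieties}

\subsection{Colors and spherical roots}

We collect some standard facts; see~\cite{Kn1,Br3,Lu}.

A normal $G$-variety $X$ is \textsl{spherical} if it has an open $B$-orbit.
Its \textsl{weight lattice} $\Xi$ consists of the weights $\nu$ of the rational $B$-eigenfunctions $f_\nu$.
If $X$ is affine, the weights of the regular ones form its \textsl{weight monoid}.
The torus $A=\Hom(\Xi,\C^*)$ is a quotient of $T$.

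Each $B$-stable prime divisor $D$ defines a linear form $\rho_D:\nu\mapsto\mathrm{ord}_D f_\nu$ on $\Xi$.
It is a \textsl{color} if it is not $G$-stable.
A simple root \textsl{moves} $D$ if the corresponding minimal parabolic subgroup does not stabilize $D$.

The $G$-invariant valuations form the cone
$$
\{v\in\Hom(\Xi,\mathbb Q): v(\sigma)\leq0\mbox{ for all }\sigma\in\Sigma(X)\},
$$
where $\Sigma(X)$ is a linearly independent set of primitive elements of $\Xi$, the \textsl{spherical roots}.
We shall use the following properties.
\smallbreak\noindent
{\rm(S1)}\enspace
Spherical roots are non-negative combinations of simple roots.
Two distinct ones have non-positive product, for a rational scalar product invariant under the Weyl group.
\smallbreak\noindent
{\rm(S2)}\enspace
A simple root $\alpha\notin\Sigma(X)$ moves at most one divisor.
A simple root $\alpha\in\Sigma(X)$ moves two.
Their forms take the value $1$ on $\alpha$ and add up to $\alpha^\vee|_\Xi$, and no other $\rho_D$ is positive on $\alpha$.
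\smallbreak\noindent
{\rm(S3)}\enspace
Let $Q\supset B$ be a parabolic subgroup with Levi subgroup $L\supset T$.
If a $Q$-stable open subset of $X$ has the form $Q\times_L Z$, then $Z$ is a spherical $L$-variety with weight lattice $\Xi$.
Its spherical roots are those of $X$ which are combinations of simple roots of $L$; see~\cite{Lo1,Kn5}.

\subsection{Uniqueness and automorphisms}

\begin{theorem}(\cite[Theorems 1.2 and 1.3]{Lo1})\label{losev}
An affine spherical variety is determined up to $G$-isomorphism by its weight monoid and its spherical roots.
Among smooth affine spherical varieties, it is determined by its weight monoid alone.
\end{theorem}

A $G$-automorphism $\gamma$ of the open $G$-orbit of $X$ determines an element $c\in A$ by the rule $f_\nu\circ\gamma=\nu(c)^{-1}f_\nu$.
For $\sigma\in\Sigma(X)$, put $\sigma^N=2\sigma$ in the following four cases, and $\sigma^N=\sigma$ otherwise:
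\smallbreak\noindent
{\rm-}\enspace $\sigma$ is a simple root and the two colors it moves have the same linear form;
\smallbreak\noindent
{\rm-}\enspace $\sigma=\alpha_1+\ldots+\alpha_k$ has support of type $\mathsf B_k$, $k\geq2$, and $\alpha_2,\ldots,\alpha_k$ move no color;
\smallbreak\noindent
{\rm-}\enspace $\sigma=2\alpha_1+\alpha_2$ has support of type $\mathsf G_2$, with $\alpha_1$ short;
\smallbreak\noindent
{\rm-}\enspace $\sigma$ is not in the root lattice.

\begin{theorem}(\cite{Kn3}, \cite[Theorem 2]{Lo2})\label{automorphisms}
The map $\gamma\mapsto c$ identifies the group of $G$-automorphisms of the open orbit with the common kernel in $A$ of the characters $\sigma^N$, $\sigma\in\Sigma(X)$.
\end{theorem}

In the situation of (S3), the colors of $X$ moved by a simple root of $L$ correspond to those of $Z$ moved by this root, and have the same linear forms.
Hence, for $\sigma\in\Sigma(Z)$, the character $\sigma^N$ is the same for $Z$ and for $X$.

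\section{Multiplicity free manifolds}

\subsection{Definitions and setting}

Let $(M,\omega)$ be a compact connected Hamiltonian $K$-manifold, not reduced to a point, with moment map $\Phi$.
We view the values of $\Phi$ as complex linear forms on $\g$ which are real on $i\,\mathrm{Lie}K$.
Signs and constants are fixed as follows.
If $\omega$ is the Chern form of a holomorphic $K$-line bundle with an invariant Hermitian metric, then its holomorphic sections satisfy Kostant's formula
\begin{equation}\label{kostant}
\eta\cdot s=-\nabla_{\eta_M}s+\langle\Phi,\eta\rangle s\qquad(\eta\in\g),
\end{equation}
where $\eta_M$ is the holomorphic vector field defined by $\eta$.

Let $\psi(x)$ be the dominant element of $K\cdot\Phi(x)$.
The image $\Pol$ of $\psi$ is a convex polytope, the \textsl{moment polytope}.
We assume throughout that $M$ is \textsl{multiplicity free}, which means that the fibers of $\psi$ are single $K$-orbits.

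For $a\in\Pol$, let $S_a=\{\alpha\in S:\langle a,\alpha^\vee\rangle=0\}$.
Let $Q_a=L_aU_a$ be the corresponding parabolic subgroup containing $B$, with Levi subgroup $L_a\supset T$ and unipotent radical $U_a$.
On the relative interior $\Pol^\circ$ of $\Pol$ these groups are constant, and we write $Q$, $L$, $U$ for them.
We denote by $\n^+$ the Lie algebra of $U$ and by $\n^-$ its opposite.

By~\cite[Section 2]{Kn4}, the \textsl{cross-section} $M^\circ=\Phi^{-1}(\Pol^\circ)$ is a symplectic submanifold, and $K\times_{K\cap L}M^\circ$ is a dense open subset of $M$.
The group $K\cap L$ acts on $M^\circ$ through a free action of a compact torus $A_c$.
The character group $\Xi$ of $A_c$ is the \textsl{weight lattice} of $M$.
Knop proved in~\cite{Kn4} that $(\Xi,\Pol)$ determines $(M,\omega,\Phi)$.

\subsection{Local roots and symplectic automorphisms}

Near $\psi^{-1}(a)$, the manifold $M$ is described by a smooth affine spherical $L_a$-variety with weight monoid
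$$
\Xi\cap\R_{\geq0}(\Pol-a),
$$
the \textsl{local model} at $a$; see~\cite[Section 2]{Kn4}.
It is unique by Theorem~\ref{losev}.
Let $\Sigma_a$ be its set of spherical roots and $W_a$ the group generated by the reflections in them.
This group acts on $A_c$, and on the affine span of $\Pol$ with $a$ as origin.

\begin{definition}
The set of \textsl{local roots} of $M$ is $\Sigma_M=\bigcup_{a\in\Pol}\Sigma_a$.
\end{definition}

Let $\mathcal A$ be the group of $K$-equivariant symplectomorphisms of $M$.
Its elements change $\Phi$ by a constant, which is zero since $M$ is compact.
Thus they act on $M^\circ$ by $m\mapsto u(\Phi(m))\cdot m$, for some map $u:\Pol^\circ\to A_c$.
The time one flow of an invariant Hamiltonian $h\circ\psi$ is given by $u=\exp(dh)$, for a suitable normalization of $\exp:\Hom(\Xi,\R)\to A_c$.

\begin{theorem}(\cite{Kn4})\label{knop}
{\rm(i)} The smooth invariant functions on $M$ are the functions $h\circ\psi$, where $h$ is smooth on $\Pol$ and its Taylor series at each $a\in\Pol$ is $W_a$-invariant.
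\smallbreak\noindent
{\rm(ii)} The elements of $\mathcal A$ correspond to the smooth maps $u:\Pol\to A_c$, locally of the form $\exp(dh)$ with $h$ smooth, such that for each $a\in\Pol$ the Taylor series of $u$ at $a$ is $W_a$-equivariant and $\sigma^N(u(a))=1$ for all $\sigma\in\Sigma_a$.
\end{theorem}

The constant maps in (ii) form the compact subgroup
$$
C=\{c\in A_c:\sigma^N(c)=1\mbox{ for all }\sigma\in\Sigma_M\}
$$
of $\mathcal A$.
If $t\in T\cap K$ lifts $c\in C$, then $c$ acts by
\begin{equation}\label{constant}
k\cdot m\longmapsto kt\cdot m\qquad(k\in K,\ m\in M^\circ).
\end{equation}

\subsection{K\"ahler structures}

Let $\J$ be the space of integrable $K$-invariant complex structures on $M$ for which $\omega$ is a K\"ahler form.
\textsl{From now on we assume that $\J$ is not empty.}

For $J\in\J$, the action of $K$ extends to $G$, and $(M,J)$ is a smooth projective spherical variety~\cite{HW}.
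Its weight lattice is $\Xi$; this will be seen again in Lemma~\ref{critical}.
We write $\Sigma(J)$ for its set of spherical roots.

\begin{theorem}(\cite[Theorem 8.3]{Lo1}; see also \cite[Section 7]{CPV})\label{classes}
If $J,J'\in\J$ and $\Sigma(J)=\Sigma(J')$, then the $G$-varieties $(M,J)$ and $(M,J')$ are isomorphic.
\end{theorem}

\section{K\"ahler structures and spherical roots}

The three propositions of this section are proved in Section~\ref{Proofs}.

\begin{proposition}\label{local}
For every $J\in\J$ and $a\in\Pol$, the set $\Sigma_a$ consists of the elements of $\Sigma(J)$ which are combinations of roots in $S_a$, and the characters $\sigma^N$ agree.
In particular $\Sigma_M\subset\Sigma(J)$.
\end{proposition}

\begin{definition}
A structure $J\in\J$ is \textsl{minimal} if $\Sigma(J)=\Sigma_M$.
The minimal structures form a subspace $\Jmin$ of $\J$.
\end{definition}

It is not yet clear that minimal structures exist; this will be part of Theorem~\ref{contraction}.

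\subsection{The weights of a complex structure}

Consider the Hermitian form $q(v)=i\omega(v,\bar v)$ on $T_xM\otimes\C$.
A compatible complex structure on $T_xM$ amounts to a complex Lagrangian subspace $T^{0,1}_x$ on which $q$ is positive definite.
We call such Lagrangians \textsl{positive}.
If $\Lambda_0$ is one of them, the positive Lagrangians are the graphs of the maps $\mu:\Lambda_0\to\overline{\Lambda_0}$ which are symmetric with respect to $\omega$ and have norm less than $1$.
So $\Lambda_0$ identifies the complex manifold of positive Lagrangians with a bounded \textsl{convex} domain, the Siegel disc.

At a point $m\in M^\circ$, the infinitesimal action of $K$ gives a decomposition
\begin{equation}\label{splitting}
T_mM\otimes\C=\n^-\oplus\n^+\oplus E,\qquad E=T_mM^\circ\otimes\C.
\end{equation}
Let $T$ act on this space by the adjoint action on $\n^\pm$ and trivially on $E$.
We denote this action by $\star$.
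It preserves $\omega$, and the complexified infinitesimal action $\g\to T_mM\otimes\C$ intertwines $\Ad$ and $\star$.

Let $c$ and $t$ be as in~(\ref{constant}).
The diffeomorphism $t^{-1}\circ c$ sends $k\cdot m'$ to $t^{-1}kt\cdot m'$, for $m'\in M^\circ$.
So it fixes $m$, and its differential there is $v\mapsto t^{-1}\star v$.
Since every $J\in\J$ is invariant under $t$, we get
\begin{equation}\label{pullback}
T^{0,1}_m(c^*J)=t\star T^{0,1}_m(J).
\end{equation}

\begin{proposition}\label{weights}
Let $J\in\J$ and $m\in M^\circ$.
There is a $T$-stable positive Lagrangian $\Lambda_0$ such that $T^{0,1}_m(J)$ is the graph of a map $\Lambda_0\to\overline{\Lambda_0}$ whose $T$-weights all lie in $\Xi\cap\R_{\geq0}\Sigma(J)$.
If $J$ is minimal, these weights are trivial on $C$, so that $C$ preserves $J$.
\end{proposition}

\subsection{The contraction}

\begin{lemma}\label{circle}
There is a cocharacter $\lambda$ of $T$ such that $\langle\lambda,\sigma\rangle=0$ for $\sigma\in\Sigma_M$, and $\langle\lambda,\sigma\rangle>0$ for all $J\in\J$ and all $\sigma\in\Sigma(J)\setminus\Sigma_M$.
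\end{lemma}

\begin{proof}
Let $\pi$ be the orthogonal projection of the space of rational weights onto $\Sigma_M^\perp$.
Take $\sigma\in\Sigma(J)\setminus\Sigma_M$ and write $\pi(\sigma)=\sigma+\sum_{\tau\in\Sigma_M}x_\tau\tau$.
By Proposition~\ref{local} and (S1), we have
$$
\sum_\tau x_\tau(\tau,\tau')=-(\sigma,\tau')\geq0\qquad(\tau'\in\Sigma_M).
$$
The Gram matrix of $\Sigma_M$ is positive definite with non-positive off-diagonal entries, so its inverse has non-negative entries.
Thus all $x_\tau$ are non-negative, and $\pi(\sigma)$ is a non-zero non-negative combination of simple roots.
Let $\rho^\vee$ be the half sum of the positive coroots.
A sufficiently divisible positive multiple of $\rho^\vee\circ\pi$ has the required properties.
\end{proof}

For $|z|=1$, the image of $\lambda(z)$ in $A_c$ belongs to $C$.
Let $c_z\in\mathcal A$ be the corresponding automorphism.
This circle action is smooth: it is the flow of a multiple of $\lambda\circ\psi$, which is a smooth function by Theorem~\ref{knop}.
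Let $\Delta\subset\C$ be the closed unit disc.

\begin{theorem}\label{contraction}
There is a continuous map $\Delta\times\J\to\J$, $(z,J)\mapsto J_z$, holomorphic in $z$ for $|z|<1$, with the following properties.
\smallbreak\noindent
{\rm(i)}\enspace $J_z=c_z^*J$ if $|z|=1$; in particular $J_1=J$.
\smallbreak\noindent
{\rm(ii)}\enspace If $z\neq0$, the $G$-varieties $(M,J_z)$ and $(M,J)$ are isomorphic.
\smallbreak\noindent
{\rm(iii)}\enspace $J_0$ is minimal. If $J$ is minimal, then $J_z=J$ for all $z$.
\end{theorem}

\begin{proof}
Choose a compatible almost complex structure $I$ invariant under the compact group $K\times C$.
Using $T^{0,1}(I)$ as reference Lagrangian, we describe compatible almost complex structures by sections $\mu$ of a bundle of Siegel discs.
Fix $J\in\J$.
For $|\zeta|=1$, let $\mu_\zeta$ be the section which describes $c_\zeta^*J$.
For $|z|<1$, put
\begin{equation}\label{poisson}
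\mu_z=\frac1{2\pi}\int_0^{2\pi}\frac{1-|z|^2}{|e^{i\theta}-z|^2}\,\mu_{e^{i\theta}}\,d\theta .
\end{equation}
By convexity, $\mu_z$ defines a smooth $K$-invariant compatible almost complex structure $J_z$.
The Poisson kernel is an approximate identity, and one may differentiate along $M$ under the integral sign.
Hence $J_z$ is continuous in $(z,J)\in\Delta\times\J$.

We claim that $\mu_z(x)$ is holomorphic in $z$ for every $x\in M$.
By $K$-invariance and density, it is enough to treat a point $m\in M^\circ$.
Let $\Lambda_0$ be as in Proposition~\ref{weights}, and write $T_m^{0,1}(J)$ as the graph of $\sum_\nu\beta_\nu$, where $\beta_\nu$ has weight $\nu$.
By~(\ref{pullback}), for $|z|=1$ the Lagrangian $T_m^{0,1}(c_z^*J)$ is the graph of
$$
\beta(z)=\sum_\nu z^{\langle\lambda,\nu\rangle}\beta_\nu .
$$
By Lemma~\ref{circle}, this is a polynomial in $z$.
By the maximum principle, $\|\beta(z)\|<1$ on all of $\Delta$.
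The graphs of the $\beta(z)$ therefore form a holomorphic disc of positive Lagrangians.
In the chart given by $I$, this disc is holomorphic with boundary values $\mu_\zeta(m)$, so it equals their Poisson integral.
This proves the claim, and also shows that
\begin{equation}\label{complextime}
T^{0,1}_m(J_z)=\lambda(z)\star T^{0,1}_m(J)\qquad(z\neq0).
\end{equation}

Let $\mathrm{pr}^{1,0}$ and $\mathrm{pr}^{0,1}$ be the projections defined by $I$.
The structure $J_z$ is integrable if and only if
$$
(\mathrm{pr}^{1,0}-\mu_z\circ\mathrm{pr}^{0,1})\,[v+\mu_zv,\,w+\mu_zw]=0
$$
for all local sections $v,w$ of $T^{0,1}(I)$.
The left hand side is continuous on $\Delta$ and holomorphic inside.
It vanishes on the boundary, hence everywhere.
So $J_z\in\J$, and (i) holds by construction.

The isotropy Lie algebra of $m$ in the $G$-variety $(M,J)$ is the preimage of $T^{0,1}_m(J)$ under $\g\to T_mM\otimes\C$.
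Moreover, $m$ lies in the open $B$-orbit, by Lemma~\ref{critical} below.
By~(\ref{complextime}), the open $G$-orbits of $(M,J)$ and $(M,J_z)$, $z\neq0$, have conjugate isotropy Lie algebras.
They thus have a common finite cover, hence the same valuation cone.
Their weight lattices are both $\Xi$.
So $\Sigma(J_z)=\Sigma(J)$, and Theorem~\ref{classes} gives (ii).

Finally, $\mu_0$ is an average over the circle, so each $c_z$ is a $G$-automorphism of $(M,J_0)$.
It sends $m$ to $\lambda(z)\cdot m$.
Evaluating the functions $f_\nu$ at $m$, we see that the associated element of $A$ is the image of $\lambda(z)$.
By Theorem~\ref{automorphisms}, $\lambda$ vanishes on $\Sigma(J_0)$.
Hence $J_0$ is minimal, by Lemma~\ref{circle}.
The rest of (iii) follows from the last assertion of Proposition~\ref{weights}.
\end{proof}

\subsection{Contractibility}

\begin{proposition}\label{minimal}
The space $\Jmin$ is contractible.
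\end{proposition}

\begin{theorem}\label{main}
Let $M$ be a compact connected multiplicity free Hamiltonian $K$-manifold.
If the space $\J$ of its invariant compatible complex structures is not empty, then it is contractible.
\end{theorem}

\begin{proof}
For $z\in[0,1]$, Theorem~\ref{contraction} gives a deformation retraction of $\J$ onto $\Jmin$.
Now apply Proposition~\ref{minimal}.
\end{proof}

\begin{corollary}\label{deformation}
Let $X$ and $X'$ be smooth projective spherical $G$-varieties with the same weight lattice.
Suppose that they carry $K$-invariant K\"ahler forms with the same moment polytope.
Then there are two smooth proper holomorphic families of $G$-varieties over a disc which have the same central fiber, and whose other fibers are all isomorphic to $X$ and to $X'$ respectively.
\end{corollary}

\begin{proof}
By Knop's uniqueness theorem, we may write $X=(M,J)$ and $X'=(M,J')$ with $J,J'\in\J$.
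Take the families $J_z$ and $J'_z$.
Their central fibers are minimal, hence isomorphic by Theorem~\ref{classes}.
\end{proof}

\begin{remark}
If the K\"ahler class of $X$ is anticanonical, the common central fiber is a Fano variety, since all compatible structures have the same first Chern class.
A degeneration of this kind was found by Pasquier and Perrin~\cite{PP}: the Grassmannian of isotropic planes in $\C^7$ specializes to a smooth horospherical $\mathsf G_2$-variety.
\end{remark}

There is in general no canonical structure at the opposite end.

\begin{example}
Let $G=\mathrm{SL}_2\times\mathrm{SL}_2$, with simple roots $\alpha,\beta$, and let
$$
X_0=\mathbb P\bigl(\mathcal O\oplus\mathcal O(-2,0)\oplus\mathcal O(-2,-2)\bigr)\longrightarrow\mathbb P^1\times\mathbb P^1 .
$$
Let $M$ be $X_0$ with an invariant K\"ahler form.
Then $\Sigma(X_0)=\emptyset$ and $\Xi=\mathbb Z\alpha+\mathbb Z\beta$, and $\Pol$ is a triangle.
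Up to exchanging $\alpha$ and $\beta$, its inward normals take the values $(1,0)$, $(0,-1)$ and $(-1,1)$ on $(\alpha,\beta)$.

Replace the first two summands, or the last two, by their non-split extension.
This gives two small equivariant deformations of $X_0$, hence two elements of $\J$ by Moser's argument.
Their sets of spherical roots are $\{\alpha\}$ and $\{\beta\}$.

No $J\in\J$ has both roots.
Otherwise, by (S2) and Lemma~\ref{polytope} below, both colors moved by $\alpha$ would have the form $(1,0)$, and those moved by $\beta$ would have the forms $(-1,1)$ and $(1,1)$.
The last one is positive on $\alpha$, contrary to (S2).
\end{example}

\section{Proofs}\label{Proofs}

\subsection{Auxiliary lemmas}

Fix $J\in\J$ and put $X=(M,J)$.
Until Lemma~\ref{critical} is proved, $\Xi$ denotes the weight lattice of $X$.
The letter $D$ runs over the $B$-stable prime divisors.
Choose a linearization of each $\mathcal O(D)$.
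Its canonical section $s_D$ is a $B$-eigenvector, of weight $\varpi_D$ say.
This weight is dominant, and $\langle\varpi_D,\alpha^\vee\rangle>0$ exactly when $\alpha$ moves $D$.
Since $X$ is rational, $H^2_K(M,\R)=\mathrm{Pic}^G(X)\otimes\R$.
Let $\kappa$ be the class of $(\omega,\Phi)$ in this space.

\begin{lemma}(\cite{Br1,Br2}; see also \cite{CPV})\label{polytope}
The affine span of $\Pol$ is a translate of $\Xi\otimes\R$.
On it there are affine functions $\ell_D$, with linear parts $\rho_D$, such that $\Pol=\{\ell_D\geq0\mbox{ for all }D\}$.
For each $a\in\Pol$ there is a real character $\chi_a$ of $G$ with
\begin{equation}\label{class}
a=\chi_a+\sum_D\ell_D(a)\varpi_D,\qquad
\kappa=\chi_a+\sum_D\ell_D(a)[\mathcal O(D)].
\end{equation}
If $D$ is $G$-stable, the minimum of $\ell_D$ on $\Pol$ is $0$.
\end{lemma}

\begin{proof}
For rational $\kappa$ this is Brion's description of the moment polytope.
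A rational point $a$ is the normalized weight of a $B$-eigensection, and $\sum\ell_D(a)D$ is its normalized divisor.
The last assertion holds because the restriction of the sections of a very ample bundle to a $G$-stable divisor is a non-zero $G$-map.

In general, approximate $(\omega,\Phi)$ by invariant K\"ahler forms and moment maps with rational classes.
The moment polytopes converge.
So do the polytopes defined by the inequalities, since their normals are fixed.
The assertions pass to the limit.
\end{proof}

Pairing~(\ref{class}) with a simple coroot gives
\begin{equation}\label{coroot}
\langle a,\alpha^\vee\rangle=\sum_D\ell_D(a)\langle\varpi_D,\alpha^\vee\rangle .
\end{equation}
Thus $\ell_D(a)=0$ whenever $D$ is moved by a root in $S_a$.

Let $X_a$ be the complement of the divisors $D$ with $\ell_D(a)>0$.
Define a morphism $\Theta_a:X_a\to\g^*$ by
$$
\langle\Theta_a(x),\eta\rangle=\chi_a(\eta)+\sum_{\ell_D(a)>0}\ell_D(a)\,\frac{(\eta\cdot s_D)(x)}{s_D(x)},
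$$
and put $Z_a=\Theta_a^{-1}(a)$.
The next lemma is the local structure theorem with real coefficients; the argument is that of Knop~\cite{Kn2}.

\begin{lemma}\label{slice}
We have $X_a=Q_a\times_{L_a}Z_a$, and $Z_a$ is a smooth affine spherical $L_a$-variety with weight monoid $\Xi\cap\R_{\geq0}(\Pol-a)$.
If $p\in\Pol^\circ$, then $X_p$ is the open $B$-orbit, and $L$ acts on $Z_p$ through a simply transitive action of $A$.
\end{lemma}

\begin{proof}
The effective $\R$-divisor $\sum\ell_D(a)D$ is ample.
Its support is therefore that of an effective ample $\mathbb Q$-divisor, and $X_a$ is affine.
By~(\ref{coroot}), the sections occurring in $\Theta_a$ are $Q_a$-eigenvectors.
So $\Theta_a$ is $Q_a$-equivariant, and by~(\ref{class}) it takes values in $a+(\mathrm{Lie}\,Q_a)^\perp$.
Since $\langle a,\beta^\vee\rangle>0$ for all roots $\beta$ of $U_a$, this affine space is the orbit $Q_a\cdot a=Q_a/L_a$.
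This gives the decomposition, and shows that $Z_a$ is smooth, affine and spherical.

The weight monoid of $Z_a$ consists of the $\nu$ for which $f_\nu$ is regular on $X_a$.
The condition is that $\rho_D(\nu)\geq0$ whenever $\ell_D(a)=0$, as required.

For $p\in\Pol^\circ$ this monoid is the group $\Xi$.
Then $\C[X_p]$ has no proper non-zero $B$-stable ideal, so $X_p$ is one orbit.
A group of dominant weights of $L$ consists of characters of $L$, which gives the last assertion.
\end{proof}

\begin{lemma}\label{critical}
For $p\in\Pol^\circ$ we have $\Phi^{-1}(p)\subset Z_p$.
In particular, $X$ and $M$ have the same weight lattice.
\end{lemma}

\begin{proof}
By~(\ref{class}) and the $\partial\bar\partial$-lemma, we can choose invariant Hermitian metrics on the $\mathcal O(D)$ whose Chern forms $\omega_D$ and moment maps $\Phi_D$ satisfy
$$
\omega=\sum\ell_D(p)\,\omega_D,\qquad\Phi=\chi_p+\sum\ell_D(p)\,\Phi_D .
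$$
The function $F=\sum\ell_D(p)\log|s_D|^2$ on $X_p$ tends to $-\infty$ at the boundary, so it has a critical point $x$.
By~(\ref{kostant}),
$$
\langle\Theta_p,\eta\rangle=\langle\Phi,\eta\rangle-\partial F(\eta_M),
$$
hence $\Phi(x)=\Theta_p(x)$.
In particular $\Phi(x)$ agrees with $p$ on $\mathrm{Lie}\,Q$.
It is real on $i\,\mathrm{Lie}K$ and vanishes on $\n^+$, so it vanishes on $\n^-$ too.
Thus $\Phi(x)=p$ and $x\in Z_p$.
Since $M$ is multiplicity free, $\Phi^{-1}(p)=(K\cap L)\cdot x\subset Z_p$.
By Lemma~\ref{slice}, $A_c$ is then the maximal compact subgroup of $A$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{local}]
By Lemmas~\ref{slice} and~\ref{critical} and Theorem~\ref{losev}, the variety $Z_a$ is the local model at $a$.
Now apply (S3) and the observation following Theorem~\ref{automorphisms}.
\end{proof}

\begin{lemma}\label{determined}
Assume that $J$ is minimal.
\smallbreak\noindent
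{\rm(i)}\enspace Every invariant K\"ahler form on $X$ with moment polytope $\Pol$ is cohomologous to $\omega$.
\smallbreak\noindent
{\rm(ii)}\enspace If $\gamma$ is a $G$-automorphism of the open $G$-orbit, then $\ell_{\gamma(D)}=\ell_D$ for every color $D$.
\end{lemma}

\begin{proof}
By~(\ref{class}), assertion (i) follows if each $\ell_D$ is determined by $X$ and $\Pol$.
Its linear part is $\rho_D$.
If $D$ is $G$-stable, its minimum on $\Pol$ is $0$.
If $D$ is moved by a simple root $\alpha\notin\Sigma(J)$, then $D$ is the only such divisor, and~(\ref{coroot}) determines $\ell_D$.
If $D$ is moved by $\alpha\in\Sigma(J)=\Sigma_M$, then $\alpha\in S_a$ for some $a\in\Pol$, and $\ell_D(a)=0$.

The colors $D$ and $\gamma(D)$ are moved by the same simple roots and have the same linear form.
So the last two cases also prove (ii).
\end{proof}

\subsection{Proof of Proposition~\ref{weights}}

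Let $m\in M^\circ$ and $p=\Phi(m)$.
Let $\mathfrak l_0$ be the kernel of the map from $\mathrm{Lie}\,L$ onto $\mathfrak a=\mathrm{Lie}\,A$.
Then $\g/\mathfrak l_0=\n^-\oplus\n^+\oplus\mathfrak a$.
For $y\in Z_p$, Lemma~\ref{slice} shows that $\n^+\oplus\mathfrak a$ maps isomorphically onto $T_yX$.
Hence the isotropy Lie algebra of $y$, taken modulo $\mathfrak l_0$, is the graph of a linear map
$$
\Gamma_y:\n^-\longrightarrow\n^+\oplus\mathfrak a .
$$
We have $\Gamma_{t\cdot y}=\Ad(t)\,\Gamma_y\,\Ad(t)^{-1}$ for $t\in T$.
In particular, the weights of $\Gamma_y$ lie in $\Xi$.

The relation between such graphs and the valuation cone goes back to Brion~\cite{Br3}; see also~\cite{KKSS}.
It depends on the choice of the base point, so we prove it for the points at hand.

\begin{lemma}\label{graph}
The weights of $\Gamma_m$ lie in $\R_{\geq0}\Sigma(J)$.
If $J$ is minimal, they are trivial on $C$.
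\end{lemma}

\begin{proof}
Let $\xi$ be a cocharacter of $T$ which is non-zero on $\Xi$ and non-negative on $\Sigma(J)$.
Then $-\xi|_\Xi$ is an invariant valuation.
Let $Y$ be the associated elementary embedding of the open $G$-orbit~\cite{Kn1}.
It is smooth, and its boundary $Y_0$ is one orbit of codimension one.
The complement $Y'$ of the closures of the colors is affine and $Q$-stable.

The $G$-stable divisors of $X$ contribute constants to $\Theta_p$.
The term of a color can be computed from its closure in $Y$, up to a constant which accounts for the choice of linearization.
Hence $\Theta_p$ extends to $Y'$.
As in Lemma~\ref{slice}, we get $Y'\cong U\times\overline{Z}$, where $\overline Z\supset Z_p$ is the smooth affine toric $A$-variety on which $f_\nu$ is regular exactly when $\langle\xi,\nu\rangle\leq0$.
Since
$$
f_\nu(\xi(s)\cdot m)=s^{-\langle\xi,\nu\rangle}f_\nu(m),
$$
the point $\xi(s)\cdot m$ has a limit in $\overline Z$ as $s\to0$.
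Here we used that $m\in Z_p$ (Lemma~\ref{critical}).

The Lie algebra $\g$ maps to the logarithmic tangent bundle $T_Y(-\log Y_0)$.
At each $y\in\overline Z$, the subalgebra $\mathfrak l_0$ maps to zero and $\n^+\oplus\mathfrak a$ maps isomorphically onto the fiber.
So $y\mapsto\Gamma_y$ extends to a morphism on $\overline Z$.
Therefore $\Gamma_{\xi(s)\cdot m}$ has a limit as $s\to0$, which means that $\xi$ is non-negative on the weights of $\Gamma_m$.
The first assertion follows by duality of cones.

Now let $J$ be minimal and $c\in C$.
By Theorem~\ref{automorphisms} and Proposition~\ref{local}, $c$ comes from a $G$-automorphism $\gamma$ of the open orbit.
By Lemma~\ref{determined}(ii), $\Theta_p\circ\gamma-\Theta_p$ is a constant character of $\g$.
It vanishes on $\mathrm{Lie}\,Q$, so it is zero.
Hence $\gamma(m)\in Z_p$.
Let $t\in T$ lift $c$.
The functions $f_\nu$ separate the points of $Z_p$, so $\gamma(m)=t\cdot m$.
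As $m$ and $\gamma(m)$ have the same stabilizer, $\Gamma_{t\cdot m}=\Gamma_m$.
This is the second assertion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{weights}]
In~(\ref{splitting}), the three summands are $q$-orthogonal.
The subspaces $\n^\pm$ are $\omega$-isotropic, dual to each other, and $\omega$-orthogonal to $E$.
On $\n^-\oplus\n^+$, the form $\omega$ is the Kirillov--Kostant form at $p$.
It is thus the same as for the flag variety with moment polytope $\{p\}$, where $T^{0,1}=\n^-$.
So $q$ is positive on $\n^-$ and negative on $\n^+$.
The image of $\mathfrak a$ lies in $E$.

Put $\Lambda=T^{0,1}_m(J)$ and write $\Gamma_m=P+R$, with $P:\n^-\to\n^+$ and $R:\n^-\to E$.
An element of $\g$ fixes $m$ exactly when its image in $T_mM\otimes\C$ is of type $(0,1)$.
Hence
\begin{equation}\label{inside}
v+Pv+Rv\in\Lambda\qquad(v\in\n^-).
\end{equation}
It follows that $\Lambda'=\Lambda\cap(\n^+\oplus E)$ has half the dimension of $E$.
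Since $q$ is positive on $\Lambda'$ and negative on $\n^+$, the space $\Lambda'$ projects isomorphically onto a positive Lagrangian $E_0$ of $E$.

Define $R^*:E\to\n^+$ by
$$
\omega(v,R^*e)=-\omega(Rv,e)\qquad(v\in\n^-,\ e\in E).
$$
This map has the same weights as $R$.
As $\Lambda'$ is $\omega$-orthogonal to the vectors~(\ref{inside}), we have $\Lambda'=\{e+R^*e:e\in E_0\}$.

Write $R=R'+R''$ according to $E=E_0\oplus\overline{E_0}$, and take $\Lambda_0=\n^-\oplus E_0$.
Then $\Lambda$ is the graph of the map
$$
\Lambda_0\longrightarrow\overline{\Lambda_0},\qquad v+e\longmapsto Pv-R^*R'v+R''v+R^*e .
$$
Since $T$ acts trivially on $E$, each weight of this map is a weight of $\Gamma_m$ or a sum of two such weights.
Lemma~\ref{graph} gives the assertions on the weights.
If $J$ is minimal and $c\in C$, then $c^*J=J$ along $M^\circ$ by~(\ref{pullback}), hence everywhere by $K$-invariance and density.
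\end{proof}

\subsection{Proof of Proposition~\ref{minimal}}

Theorem~\ref{contraction} is now proved, so $\Jmin$ is not empty.
We compare the complex structures compatible with a fixed form and the forms compatible with a fixed complex structure, as in~\cite{AGK}.

\begin{lemma}\label{retract}
The topological group $\mathcal A$ is the product of $C$ and a Fr\'echet space.
\end{lemma}

\begin{proof}
Let $\mathcal H$ be a closed complement in $C^\infty(M)^K$ to the finite dimensional subspace of those $h\circ\psi$ with $h$ affine.
Multiplying an element of $C$ by a time one flow defines a continuous homomorphism $C\times\mathcal H\to\mathcal A$.
It is injective: if $\exp(dh)$ is constant on $\Pol^\circ$, then $h$ is affine.

To prove surjectivity, take $u$ as in Theorem~\ref{knop}(ii).
Since $\Pol$ is convex, $u=\exp(dh)$ for a smooth function $h$ on $\Pol$.
For $\sigma\in\Sigma_M$, the set of $a$ with $\sigma\in\Sigma_a$ is a face of $\Pol$, by Proposition~\ref{local}.
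On this face $\sigma^N(u)=1$.
So $\langle dh,\sigma\rangle$ takes its values there in a discrete set, and is a constant $n_\sigma$.

The set $\Sigma_M$ is linearly independent.
Choose a linear function $\xi$ with $\xi(\sigma)=n_\sigma$ for all $\sigma\in\Sigma_M$, and put $h'=h-\xi$.
Then $\exp(\xi)\in C$, so the Taylor series of $\exp(dh')$ at any $a$ is $W_a$-equivariant.
Moreover, $dh'(a)$ vanishes on $\Sigma_a$, so it is fixed by $W_a$.
Hence the Taylor series of $dh'$ is equivariant, and that of $h'$ is invariant.
By Theorem~\ref{knop}(i), $h'\circ\psi$ is smooth.
The flow of its affine component lies in $C$, and surjectivity follows.

Both groups are Polish, so this continuous bijective homomorphism is a homeomorphism.
\end{proof}

\begin{lemma}\label{sections}
Let $J'\in\Jmin$.
For $J\in\Jmin$ close to $J'$, there are $G$-isomorphisms $(M,J)\to(M,J')$ which depend continuously on $J$.
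\end{lemma}

\begin{proof}
Choose an ample $G$-linearized line bundle $\mathcal L$ on $(M,J')$ whose section ring is generated in degree one, with quadratic relations.
Give it an invariant metric of positive curvature.
For every $J\in\J$ we have $H^{0,2}(M,J)=0$.
So we can remove the $(0,2)$-part of the curvature, with respect to $J$, by correcting the connection with the Green operator.
This gives invariant holomorphic structures $\mathcal L_J$ on the underlying smooth bundle, continuous in $J$, with $\mathcal L_{J'}=\mathcal L$.
They are ample for $J$ close to $J'$.

Ample bundles on projective spherical varieties have no higher cohomology~\cite{Br4}.
By invariance of the equivariant index, the $K$-modules $H^0(\mathcal L_J^k)$ do not depend on $J$.
The affine cones over the $(M,J,\mathcal L_J)$ are therefore spherical $G\times\C^*$-varieties with the same weight monoid.
They also have the same spherical roots $\Sigma_M$.
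By Theorem~\ref{losev}, the section rings are isomorphic as graded $G$-algebras.

Put $V=H^0(\mathcal L)$.
The spaces $H^0(\mathcal L_J)$ are kernels of elliptic operators and have constant dimension, so they vary continuously.
Orthogonal projection gives $K$-isomorphisms $e_J:V\to H^0(\mathcal L_J)$, continuous in $J$.
The kernel $I_J$ of the induced map $S^2V\to H^0(\mathcal L_J^2)$ has constant dimension, so it varies continuously in a Grassmannian.
By the previous paragraph, it lies in the orbit of $I_{J'}$ under the torus $\Aut^G(V)$.
This orbit is locally closed, and its orbit map has local continuous sections.
We may therefore modify $e_J$ continuously so that $I_J=I_{J'}$.

The embeddings $(M,J)\to\mathbb P(V^*)$ given by the $e_J$ now have the same image, namely $(M,J')$.
They are the required isomorphisms.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{minimal}]
Fix $J\in\Jmin$, and let $N$ be the group of $G$-automorphisms of $X=(M,J)$.
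By Theorem~\ref{automorphisms} and Proposition~\ref{local}, $N$ embeds in the complexification of $C$.
By Proposition~\ref{weights} it contains $C$, and by~(\ref{constant}) the embedding is the identity on $C$.
Being a complex Lie group, $N$ equals the complexification of $C$.
In particular, $C\to N$ is a homotopy equivalence.

Let $\mathcal E$ be the space of $K$-equivariant diffeomorphisms $\varphi$ of $M$ such that $\varphi^*J\in\J$.
The map
$$
\mathcal E\longrightarrow\Jmin,\qquad\varphi\longmapsto\varphi^*J,
$$
is surjective by Theorem~\ref{classes}, and its fibers are the cosets $N\varphi$.
It has local continuous sections by Lemma~\ref{sections}.
It is thus a principal $N$-bundle.

Let $\mathcal K$ be the convex set of invariant K\"ahler forms on $X$ cohomologous to $\omega$.
For $\varphi\in\mathcal E$, the form $\varphi_*\omega$ is K\"ahler on $X$ and has moment polytope $\Pol$.
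By Lemma~\ref{determined}(i), it belongs to $\mathcal K$.
Conversely, let $\omega'=\omega+dd^cf\in\mathcal K$.
Moser's argument along the segment from $\omega$ to $\omega'$, with primitive $d^cf$, gives an equivariant diffeomorphism $\theta(\omega')$ with $\theta(\omega')_*\omega=\omega'$.
It depends continuously on $\omega'$, and $\theta(\omega)$ is the identity.
Hence
$$
\mathcal K\times\mathcal A\longrightarrow\mathcal E,\qquad(\omega',g)\longmapsto\theta(\omega')\circ g,
$$
is a homeomorphism.

By Lemma~\ref{retract}, the inclusion $C\to\mathcal E$ is a homotopy equivalence.
So is the inclusion of the fiber $N\to\mathcal E$.
The homotopy exact sequence shows that $\Jmin$ is path connected and that all its homotopy groups vanish.

Finally, $\mathcal E$ is a metrizable Fr\'echet manifold.
The space $\Jmin$ is metrizable, and it is locally a retract of an open subset of $\mathcal E$.
It is therefore an absolute neighborhood retract, and has the homotopy type of a CW complex.
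Being weakly contractible, it is contractible.
\end{proof}

\end{document}
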